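\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{theorem*}{Theorem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\poly}{\mathrm{poly}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Trace Reconstruction: Quasipolynomial Bounds for\\ Matrices, Tensors and Sparse Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Trace reconstruction asks how many independent outputs of a deletion channel are needed to identify its input. Krishnamurthy, Mazumdar, McGregor and Pal introduced a version for matrices, in which whole rows and columns are deleted, and a version parameterized by sparsity. We improve the best bounds for both versions and for the original problem. For any constant deletion probability we prove:
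\begin{enumerate}
\item $\exp((\log n)^{4+o(1)})$ traces suffice for an arbitrary $\sqrt n\times\sqrt n$ matrix, and $\exp((\log n)^{2d+o(1)})$ traces suffice for a tensor of fixed order $d$. The best previous bound for matrices was $\exp(\tilde O(n^{3/14}))$.
\item $\exp((\log n)^{2+o(1)})$ traces suffice for an arbitrary string of length $n$. The best previous bound was $\exp((\log n)^{3+o(1)})$.
\item $\poly(n)\cdot\exp((\log k)^{2+o(1)})$ traces suffice for a string with $k$ ones, or with $k$ runs. This is polynomial for $k\le\exp((\log n)^{1/2-\varepsilon})$, with no assumption that the ones are separated.
\end{enumerate}
\end{abstract}

\section{Introduction}

Levenshtein~\cite{Lev} asked how many corrupted copies of a word are needed to determine it. The probabilistic form of this question for deletions is due to Batu et al.~\cite{BKKM}. Each bit of an unknown $x\in\{0,1\}^n$ is deleted independently with probability $p=1-q$, and the surviving bits form a \emph{trace}. The task is to recover $x$ from as few independent traces as possible.

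For constant $p$, De et al.~\cite{DOS} and Nazarov and Peres~\cite{NP} showed that $\exp(O(n^{1/3}))$ traces suffice, and Chase~\cite{Chase} lowered this to $\exp(\tilde O(n^{1/5}))$. In 2026, Burudgunte, Valiant and Wang~\cite{BVW} proved a quasipolynomial bound. A preprint of OpenAI~\cite{OAIupper} sharpened it to
\[
\exp\big(O(q^{-1}(\log n)^3(\log\log n)^6)\big).
\]
Companion preprints give a quasipolynomial-time algorithm~\cite{OAItime} and show that $n^{\Omega(\log\log n)}$ traces are necessary for every fixed $p\in(0,1)$~\cite{OAIlower}.

We are concerned with two variants studied by Krishnamurthy et al.~\cite{KMMP}. In the first, the input is a binary tensor of order $d$ with $n$ entries, and every slice in each of the $d$ directions is deleted independently with probability $p$. For $\sqrt n\times\sqrt n$ matrices they proved the bound $\exp(O(n^{1/4}\sqrt{p\log n}/q))$. For constant $p$, Zhong and Zhang~\cite{ZZ} improved this to $\exp(\tilde O(n^{3/14}))$, and they obtained $\exp(\tilde O(n^{3/(5d)}))$ for cubical tensors of order $d$. In the second variant the input is a string with at most $k$ ones. For constant $p$, it is shown in~\cite{KMMP} that $\exp(O(k^{1/3}\log^{2/3}n))$ traces suffice when $k=\Omega(\log n)$. Polynomial bounds are known when $k=O(\log n)$ or when the ones are far apart~\cite{KMMP,ALN}.

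\subsection{Our Results}

All our results concern sample complexity; the estimators are not efficient. The shape of the input and the probability $p$ are known. \emph{With high probability} means with probability at least $1-2^{-n}$, for every input.

\subsubsection{Generalizations}

Our main result is a quasipolynomial bound in every fixed dimension.

\begin{theorem}\label{thm:main}
Fix $d\ge1$. For every $q\in(0,1]$ and $n\ge 3$,
\[
\exp\Big(q^{-1}(\log n)^{2d}\,e^{O_d(\sqrt{\log\log n})}\Big)
\]
traces suffice to recover an arbitrary binary tensor of order $d$ with $n$ entries, with high probability.
\end{theorem}

For matrices the bound is $\exp(q^{-1}(\log n)^{4+o(1)})$. To our knowledge, all earlier bounds for $d\ge2$ and constant $p$ are exponential in a power of $n$. For strings the bound is $\exp(q^{-1}(\log n)^{2+o(1)})$, which lowers the exponent $3$ of~\cite{OAIupper} to $2$ and has the same dependence on $q$. (For very small $p$, such as $p\le n^{-\varepsilon}$, a finer bound in~\cite{OAIupper} remains better.)

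No polynomial bound is possible. Write a string along one fiber of an otherwise zero cubical tensor. A trace of the tensor can be simulated from a trace of the string, so the lower bound $n^{\Omega(\log\log n)}$ of~\cite{OAIlower} holds for each fixed $d$. Theorem~\ref{thm:main} does not match it: for constant $p$, the logarithm of the sample complexity lies between $\Omega(\log n\log\log n)$ and $(\log n)^{2d+o(1)}$.

\subsubsection{Parameterizations}

A \emph{run} is a maximal block of equal bits. A string with $k$ ones has at most $2k+1$ runs, so the next theorem covers sparse strings.

\begin{theorem}\label{thm:runs}
Fix $p<1$, and let $k\ge3$. Then
\[
n^{O(1)}\exp\Big((\log k)^2\,e^{O(\sqrt{\log\log k})}\Big)
\]
traces suffice to recover any $x\in\{0,1\}^n$ with at most $k$ runs, with high probability.
\end{theorem}

Thus $\poly(n)$ traces suffice whenever $k\le\exp((\log n)^{1/2-\varepsilon})$ for a fixed $\varepsilon>0$. Some polynomial factor is needed, because locating a single $1$ takes $\Omega(n)$ traces~\cite{KMMP}. The second factor is the bound of Theorem~\ref{thm:main} for strings of length $k$, so lowering its exponent would improve the general bound as well.

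\subsection{Our Techniques}

We follow the multiscale strategy of Burudgunte, Valiant and Wang~\cite{BVW}. Suppose that a statistic separates two strings near their first difference, at frequency about $1/\rho$. The difference of its values starts abruptly, so its Fourier transform is rarely tiny. From this one finds a product of a few copies of the statistic that separates the strings at frequency about $1/\rho^2$. After about $\log_2\log n$ such steps the frequency is low enough to be seen in a trace.

The closest earlier work is~\cite{OAIupper}. It runs this induction on generating functions of the source string, indexed by their last position. It also uses Poisson's inequality to choose reference pairs of frequencies, and compares their phases through products of two, three and four Fourier coefficients. All of these ideas appear in our Section~\ref{sec:sequences}. In~\cite{OAIupper}, each step multiplies the logarithm of the inverse signal by $8$, which leads to the exponent $3=\log_28$.

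We reduce this factor to $4+o(1)$. To do so we keep separating statistics at \emph{all} scales. The statistic at one scale supplies the reference pairs for the next, and a doubly exponential decay along the scales gives the contradiction. Two further changes keep other costs below $(\log n)^{2+o(1)}$. The scale grows slowly at first, which controls the error caused by overlapping copies of a statistic. Also, when we pass to traces, each gap in a statistic is charged according to its own scale rather than the largest one.

The resulting Proposition~\ref{prop:probe} holds for arbitrary bounded complex sequences, and it does not involve the channel. For Theorem~\ref{thm:main} we can therefore apply it along one direction after another, as in the dimension reduction of~\cite{ZZ}. We return to traces only once, through a multivariate form of the generating function identity of~\cite{DOS,NP}; see also~\cite{Chase,CDLSS,ZZ}.

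Theorem~\ref{thm:runs} is a reduction to the case $d=1$. We approach the first difference in $O(\log\log n)$ jumps, using the ends of long runs as landmarks. This resembles the recursive alignment of~\cite{KMMP}. A landmark may be deleted, and we correct for this by analytic continuation, which removes the need for a separation promise.

\paragraph{Notation}
We write $\NN=\{0,1,\dots\}$ and $[m]=\{1,\dots,m\}$, and we index strings and tensors from $0$. Logarithms are natural unless a base is shown. For $g\in\NN^m$ and $Z\in\CC^m$, let $Z^g=\prod_lZ_l^{g_l}$. We denote a trace of $X$ by $\tilde X$, and the total variation distance between the laws of $\tilde X$ and $\tilde Y$ by $\TV(X,Y)$.

\section{Separating Sequences at Low Frequency}\label{sec:sequences}

In this section a \emph{sequence} is a function $u:\ZZ\to\CC$ with $|u|\le1$ and $u(t)=0$ for $t<0$. For $\Re s>0$ put
\[
c_s=1-e^{-\Re s},\qquad (K_su)(t)=c_s\sum_{a\ge0}e^{-sa}u(t-a).
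\]
Then $K_su$ is again a sequence, and $1/c_s\le1+1/\Re s$.

\begin{definition}
The maps $u\mapsto u$ and $u\mapsto\bar u$ are \emph{statistics}. If $g_1,\dots,g_r$ are statistics and $1\le r\le4$, then so is $u\mapsto\prod_{l=1}^rK_{s_l}g_l[u]$. A \emph{probe} is a functional
\[
\Psi[u]=c_{s_0}\sum_{t\ge0}e^{-s_0t}f[u](t),
\]
where $f$ is a statistic and $\Re s_0>0$. The numbers $s$ in the expression for a statistic or probe, counted with multiplicity, are its \emph{labels}. Its \emph{cost} is the sum of $1+\log(1/c_s)$ over its labels.
\end{definition}

For every statistic, $f[u]$ is a sequence whose value at $t$ depends only on the values of $u$ at positions up to $t$. Hence $|\Psi[u]|\le1$. The complex conjugate of a statistic is a statistic, with conjugate labels.

Fix sequences $u,v$ that agree at all positions before $t^*\ge0$. For a statistic $f$, write $f^u(t)=f[u](t^*+t)$ and $f^v(t)=f[v](t^*+t)$. These agree for $t<0$. Define
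\[
\Delta_f(s)=\sum_{t\ge0}e^{-st}\big(f^u(t)-f^v(t)\big).
\]
Let $M$ be a power of two that exceeds a sufficiently large absolute constant. A \emph{scale} is a number of the form $2^j$ with $j\in\ZZ$.

\begin{definition}
A statistic $f$ \emph{separates at scale $\rho$ with exponent $E$} if $|\Delta_f(1/\rho+i\omega)|\ge e^{-E}$ for some real $\omega$ with $|\omega|\le M^2/\rho$.
\end{definition}

\subsection{Passing to a larger scale}

Put $b=3+\log_2M$ and $R=M^{4b+3}$.

\begin{lemma}[One Step]\label{lem:step}
There is an absolute constant $C_0$ with the following property. Let $\rho\ge1$ and $\sigma\ge4M\rho$ be scales, and let $E\ge\max(M^2,M\log\sigma)$. Suppose that for $j=0,\dots,b$ the statistic $f_j$ separates at scale $\rho_j=M^{4(j-b)}\rho$ with exponent $E$. Then some statistic
\begin{equation}\label{eq:new}
f=\prod_{l=1}^rK_{s_l}g_l,\qquad r\le4,\quad g_l\in\{f_0,\bar f_0,\dots,f_b,\bar f_b\},\quad\Re s_l=1/\sigma,\quad|\Im s_l|\le R/\rho,
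\end{equation}
separates at scale $\sigma$ with exponent $(4+C_0/M)E$.
\end{lemma}

For the rest of this subsection we keep these hypotheses and set
\[
P=e^{E/M},\qquad\ell=\sigma/M,\qquad L=\lceil E\rceil\ell,\qquad\Omega=\frac{M^2}{6\sigma}.
\]
Note that $\ell\ge4\rho$ is an integer. The hypotheses give $M,R,E,\sigma\le P$, and hence $L\le P^2$ and $e^{L/\sigma}\le P^2$. Implicit constants in this subsection are absolute; in particular they do not depend on $M$ or $C_0$.

Let $w:\ZZ\to[0,1]$ be the convolution of the indicator of $[-L,L]$ with $\lceil E\rceil$ copies of the uniform distribution on $\{0,\dots,\ell-1\}$. This standard cutoff (compare~\cite[Section~1.3]{Hor}) is supported in $[-L,2L]$ and equals $1$ on $[0,L]$. Let $S=\sum_tw(t)$. For a statistic $g$ and a real $\xi$, define
\[
U_g(\xi)=\frac1{2S}\sum_{t\in\ZZ}w(t)g^u(t)e^{-i\xi t},\qquad
V_g(\xi)=\frac1{2S}\sum_{t\in\ZZ}w(t)g^v(t)e^{-i\xi t}.
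\]
Both have modulus at most $1/2$. Also $\overline{U_g(\xi)}=U_{\bar g}(-\xi)$, and likewise for $V$. The next lemma says that a product of such coefficients, with total frequency near zero, is controlled by statistics at scale $\sigma$. It is proved in Appendix~\ref{app:window}.

\begin{lemma}[Products of Coefficients]\label{lem:window}
Let $g_1,\dots,g_r$ be statistics with $r\le4$, and let $\xi_1,\dots,\xi_r$ be real with $|\sum_l\xi_l|\le\Omega$. Suppose that $|\Delta_f(1/\sigma+i\omega)|\le\epsilon$ whenever $|\omega|\le M^2/\sigma$ and $f=\prod_lK_{s_l}g_l$ with $\Re s_l=1/\sigma$ and $|\Im s_l+\xi_l|\le\Omega$. Then
\[
\Big|\prod_lU_{g_l}(\xi_l)-\prod_lV_{g_l}(\xi_l)\Big|\le P^{O(1)}(\epsilon+e^{-6E}).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Suppose that the conclusion fails, and let $\epsilon=e^{-4E}P^{-C_0}$. We may assume $M\ge C_0$, so that $e^{-6E}\le\epsilon$. Put
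\[
I_j=[-3M^2/\rho_j,\ 3M^2/\rho_j].
\]
These intervals are nested and decreasing, and $3M^2/\rho_0+\Omega\le R/\rho$. So Lemma~\ref{lem:window} gives
\begin{equation}\label{eq:products}
\Big|\prod_{l=1}^rU_{g_l}(\xi_l)-\prod_{l=1}^rV_{g_l}(\xi_l)\Big|\le\epsilon_1:=P^{O(1)}\epsilon
\end{equation}
for all $g_l$ as in~\eqref{eq:new} and all $\xi_l\in I_0$ with $|\sum_l\xi_l|\le\Omega$. Abbreviate $U_j=U_{f_j}$, $V_j=V_{f_j}$ and $H_j=U_j-V_j$.

\medskip\noindent\emph{Reference pairs.}
The entire function
\[
\mathcal H_j(s)=\frac1{2S}\sum_{t\ge0}w(t)\big(f_j^u(t)-f_j^v(t)\big)e^{-st}
\]
is bounded by $1$ on $\Re s\ge0$, and $\mathcal H_j(i\xi)=H_j(\xi)$. Let $s=1/\rho_j+i\omega_j$ be a point at which $f_j$ separates. Since $w=1$ on $[0,L]$ and $L\ge4E\rho$,
\[
|2S\mathcal H_j(s)-\Delta_{f_j}(s)|\le2\rho e^{-L/\rho}\le\tfrac12e^{-E}.
\]
Thus $|\mathcal H_j(s)|\ge e^{-E}/(4S)$. Let $\varphi_j$ be the Cauchy density with center $\omega_j$ and width $1/\rho_j$. Poisson's inequality for the subharmonic function $\log|\mathcal H_j|$ gives
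\[
\int_{\mathbb R}\log\frac1{|H_j(\xi)|}\,\varphi_j(\xi)\,d\xi\le(1+O(1/M))E,
\]
and the integrand is nonnegative. Now let $|\tau|\le1/(M\rho_j)$. Because $|(\log\varphi_j)'|\le\rho_j$, replacing $H_j(\xi)$ by $H_j(\xi+\tau)$ increases the integral by a factor of at most $e^{1/M}$. Moreover, $\varphi_j$ gives mass at least $1-1/M$ to the interval $|\xi-\omega_j|\le M/\rho_j$. Averaging over that interval, we find $\xi=\xi_j(\tau)$ such that
\begin{equation}\label{eq:pair}
\xi,\ \xi+\tau\in I_j,\qquad|H_j(\xi)H_j(\xi+\tau)|\ge A:=e^{-2E}P^{-C_1},
\end{equation}
where $C_1$ is an absolute constant. For $j<b$ this applies to every $\tau\in I_{j+1}$, since $3M^2/\rho_{j+1}\le1/(M\rho_j)$.

Let $\mu_j=\max(|U_j|,|V_j|)$, and define the relative discrepancy
\[
\delta_j=\max_{\xi\in I_j}\frac{|H_j(\xi)|}{\mu_j(\xi)+A/16}.
\]
By~\eqref{eq:pair} with $\tau=0$, we have $A\le\delta_j\le2$ for all $j$. We will show that, if $C_0$ is large enough,
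\begin{equation}\label{eq:square}
\delta_{j+1}\le\delta_j^2/P\qquad(0\le j<b).
\end{equation}
This finishes the proof. Indeed $\delta_0/P\le P^{-1/2}$ and $2^b=8M$, so~\eqref{eq:square} gives $\delta_b\le P^{1-4M}=Pe^{-4E}<A$, a contradiction.

\medskip\noindent\emph{Two factors.}
Fix $j<b$. For $\tau\in I_{j+1}$, let $\xi=\xi_j(\tau)$, $\mu=\mu_j(\xi)$ and $\mu'=\mu_j(\xi+\tau)$. By~\eqref{eq:pair},
\[
\mu\mu'+A/8\ge(\mu+A/16)(\mu'+A/16)\ge A/\delta_j^2 .
\]
Hence $\mu\mu'\ge A/(2\delta_j^2)$, and so $\mu,\mu'\ge A/4$. For large $C_0$, inequality~\eqref{eq:products} gives $\big||U_j|^2-|V_j|^2\big|\le\epsilon_1\le A^2/64$ on $I_j$. Therefore $|U_j|^2\ge\frac34\mu_j^2$ at both $\xi$ and $\xi+\tau$. Put
\[
a_\tau=U_j(\xi+\tau)\overline{U_j(\xi)},\qquad\chi_\tau=\frac{V_j(\xi+\tau)\overline{V_j(\xi)}}{a_\tau}.
\]
We have shown that $|a_\tau|\ge B:=A/(3\delta_j^2)\ge A/12$.

\medskip\noindent\emph{Four factors.}
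Let $\tau,\tau'\in I_{j+1}$ with $|\tau-\tau'|\le\Omega$. The product $a_\tau\bar a_{\tau'}$ has total frequency $\tau-\tau'$, so~\eqref{eq:products} gives
\[
|1-\chi_\tau\bar\chi_{\tau'}|\le\eta:=\epsilon_1/B^2 .
\]
For large $C_0$ we have $\eta\le1/2$. Comparing with the case $\tau=\tau'$ yields $|\chi_\tau-\chi_{\tau'}|\le2\eta/|\chi_{\tau'}|\le3\eta$. Since $\chi_0$ is a nonnegative real number, also $|\chi_0-1|\le|\chi_0^2-1|\le\eta$. Every $\tau\in I_{j+1}$ can be reached from $0$ in $P^{O(1)}$ steps of length at most $\Omega$. Thus
\[
|\chi_\tau-1|\le P^{O(1)}\epsilon_1/B^2\qquad(\tau\in I_{j+1}).
\]

\medskip\noindent\emph{Three factors.}
The product $\bar a_\tau U_{j+1}(\tau)$ has total frequency $0$. By~\eqref{eq:products}, $|U_{j+1}(\tau)-\bar\chi_\tau V_{j+1}(\tau)|\le\epsilon_1/B$. Consequently
\[
|H_{j+1}(\tau)|\le\frac{\epsilon_1}B+P^{O(1)}\frac{\epsilon_1}{B^2}\,\mu_{j+1}(\tau).
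\]
Divide by $\mu_{j+1}(\tau)+A/16$ and use $\delta_j\le2$ to get
\[
\delta_{j+1}\le\frac{16\epsilon_1}{AB}+P^{O(1)}\frac{\epsilon_1}{B^2}\le P^{O(1)}\frac{\epsilon}{A^2}\,\delta_j^2=P^{O(1)+2C_1-C_0}\,\delta_j^2 .
\]
This proves~\eqref{eq:square} for a sufficiently large absolute constant $C_0$.
\end{proof}

\subsection{The recursion}

Fix $d\ge1$, let $N$ be sufficiently large in terms of $d$, and put $\lambda=\log\log N$. Let $M$, $\Gamma$ and $D$ be the least powers of two that are at least $\lambda$, $e^{\sqrt\lambda}$ and $(\log N)^{3d}$, respectively. Then $\Gamma\ge4M$ and
\[
\Lambda:=\Gamma R^2=e^{O(\sqrt\lambda)} .
\]
Call a label $s=\beta+i\theta$ \emph{admissible} if
\[
|\theta|\le\Lambda\beta+\sqrt{\Lambda\beta/D}.
\]
This condition is chosen so that a sum of up to $D$ admissible labels can be handled in Section~\ref{sec:tensors}.

\begin{proposition}\label{prop:probe}
There is a number $G=(\log N)^2e^{O_d(\sqrt\lambda)}$ with the following property. Let $u,v$ be sequences that agree before a position $t^*\le N$, and suppose that $|u(t^*)-v(t^*)|\ge e^{-E}$ with $E\ge1$. Then some probe $\Psi$, with admissible labels and cost at most $G$, satisfies
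\[
|\Psi[u]-\Psi[v]|\ge e^{-GE}.
\]
\end{proposition}

\begin{proof}
Define scales and exponents by
\[
\sigma_0=1,\qquad\sigma_{h+1}=\Gamma\sigma_h\max(1,\sigma_h/D),\qquad E_h=(4+C_0/M)^h\cdot2M^2E\log\Gamma .
\]
Then $\log\sigma_h\le(2^h-1)\log\Gamma$, so $E_h\ge\max(E,M^2,M\log\sigma_{h+1})$. Let $T_0=0$ and $T_{h+1}=4T_h+4(1+\log(2\sigma_{h+1}))$. Summing a geometric series gives $T_h=O(4^h\log\Gamma)$.

We claim that at every scale $\sigma\le\sigma_h$, some statistic with admissible labels and cost at most $T_h$ separates with exponent $E_h$. If $\sigma\le4M$, the identity statistic works. Indeed, $u(t^*)-v(t^*)$ is the mean of $\Delta_{\mathrm{id}}(1/\sigma+i\omega)$ over $\omega\in[-\pi,\pi]$, and $\pi\le M^2/\sigma$. This covers $h=0$.

Suppose that the claim holds for $h$, and let $4M<\sigma\le\sigma_{h+1}$. Apply Lemma~\ref{lem:step} with exponent $E_h$ and $\rho=\min(\sigma_h,\sigma/(4M))$. The resulting statistic has cost at most $T_{h+1}$ and separates at scale $\sigma$ with exponent $E_{h+1}$. Its new labels $\beta+i\theta$ have $\beta=1/\sigma$ and $|\theta|\le R/\rho$. For either value of $\rho$ we have $\sigma\le\Gamma\rho\max(1,\rho/D)$. If $\sigma\le\Gamma\rho$, then $|\theta|\le\Lambda\beta$. If $\sigma\le\Gamma\rho^2/D$, then $\theta^2\le\Lambda\beta/D$. So the new labels are admissible, and the claim follows.

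After $h_1=\lceil\log D/\log\Gamma\rceil=O_d(\sqrt\lambda)$ steps we have $\sigma_{h_1}\ge D$. From then on, $\sigma_{h_1+h}\ge D\Gamma^{2^h-1}$. Hence $\sigma_J\ge2N$ for $J=h_1+\lceil\log_2\log N\rceil+1$. Since $J=O_d(M)$,
\[
(4+C_0/M)^J=O_d(4^J)=(\log N)^2e^{O_d(\sqrt\lambda)}.
\]
Choose a scale $\sigma\in[N,2N]$. Let $f$ be the statistic given by the claim, and let $s_0=1/\sigma+i\omega$ be a point at which it separates. The label $s_0$ is admissible because $M^2\le\Lambda$. The corresponding probe has cost at most $T_J+1+\log(4N)$, and
\[
|\Psi[u]-\Psi[v]|=c_{s_0}e^{-t^*/\sigma}|\Delta_f(s_0)|\ge\frac{e^{-E_J-1}}{4N}.
\]
Both bounds have the required form.
\end{proof}

\section{Reconstructing Arbitrary Matrices and Tensors}\label{sec:tensors}

We prove a stronger form of Theorem~\ref{thm:main}, in which the bound depends only on the location of the first difference. Section~\ref{sec:runs} needs this form.

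\begin{theorem}\label{thm:tv}
Fix $d\ge1$ and let $N$ be sufficiently large in terms of $d$. Let $X\ne Y$ be binary tensors of order $d$ and of the same shape. Suppose that the lexicographically first position where they differ has all its coordinates at most $N$. Then, for every $q\in(0,1]$,
\[
\TV(X,Y)\ge\exp\Big(-q^{-1}(\log N)^{2d}e^{O_d(\sqrt{\log\log N})}\Big).
\]
\end{theorem}

Theorem~\ref{thm:main} follows, with $N$ the larger of $n$ and a constant, by the usual union bound. Suppose that any two of at most $2^n$ candidates have $\TV\ge\epsilon$. For each pair, fix an event whose two probabilities differ by at least $\epsilon$. By Hoeffding's inequality, $O(n/\epsilon^2)$ traces estimate the probabilities of all these events to within $\epsilon/3$, with high probability. The true input is then the only candidate consistent with the estimates.

\subsection{Generating functions and traces}

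Extend tensors and their traces by zeros to all of $\NN^d$. The extended trace has the law obtained by applying the channel to the extended tensor.

A \emph{pattern} consists of positive integers $m_1,\dots,m_d$ and a set $\mathcal B\subseteq[m_1]\times\dots\times[m_d]$. Put $m=\sum_rm_r$. A vector $g=(g_{r,l})\in\NN^m$ encodes indices $0\le i_{r,1}<\dots<i_{r,m_r}$ in each direction $r$ by their gaps: $g_{r,1}=i_{r,1}$, and $g_{r,l}=i_{r,l}-i_{r,l-1}-1$ for $l\ge2$. Define
\[
X_g=\prod_{(l_1,\dots,l_d)\in\mathcal B}X(i_{1,l_1},\dots,i_{d,l_d}),\qquad\Phi_X(Z)=\sum_{g\in\NN^m}X_gZ^g .
\]
The $m$ chosen slices all survive with probability $q^m$. Independently, each gap $g_{r,l}$ shrinks to a $\mathrm{Bin}(g_{r,l},q)$ variable. So, for $W$ in the open unit polydisc,
\begin{equation}\label{eq:gf}
\sum_g\EE[\tilde X_g]\,W^g=q^m\Phi_X(p+qW),
\end{equation}
where $p+qW$ is taken coordinatewise. The coefficients on the left are probabilities of events. The next lemma extends the resulting bound to points that are not of the form $p+qW$.

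\begin{lemma}[Continuation]\label{lem:lines}
Let $\Phi(Z)=\sum_{g\in\NN^m}a_gZ^g$ with $|a_g|\le1$. Suppose that all Taylor coefficients of $q^m\Phi(p+qW)$ at $W=0$ have modulus at most $\epsilon\le1$. Let $0<\kappa\le1$, and suppose that $|Z_l|<1$ and $1-|Z_l|^2\ge\kappa|1-Z_l|^2$ for every $l$. Then
\[
|\Phi(Z)|\le(4/\kappa)^m\,\epsilon^{\kappa q/5}\prod_{l=1}^m|1-Z_l|^{-2}.
\]
\end{lemma}

\begin{proof}
If $z=1-1/\zeta$, then $1-|z|^2=(2\Re\zeta-1)/|\zeta|^2$. For $\Re\zeta>1/2$ it follows that
\begin{equation}\label{eq:geo}
\sum_{a\ge0}|z|^a\le\frac{2|\zeta|^2}{2\Re\zeta-1}.
\end{equation}
Put $\zeta_l=1/(1-Z_l)$. The hypothesis says that $2\Re\zeta_l-1\ge\kappa$. Define
\[
Z_l(y)=1-\frac1{\zeta_l+y},\qquad\Theta(y)=\Phi(Z(y))\prod_l(\zeta_l+y)^{-2}.
\]
On the half-plane $\Re y\ge-\kappa/4$ the function $\Theta$ is analytic, and $|\Theta|\le(4/\kappa)^m$ by~\eqref{eq:geo}.

On the line $\Re y=1/q$ we have $Z_l(y)=p+qW_l$, where $W_l=1-1/(q(\zeta_l+y))$ and $2\Re(q(\zeta_l+y))-1\ge1$. Applying~\eqref{eq:geo} to each $W_l$ gives $|\Theta(y)|\le(2q)^m\epsilon\le(4/\kappa)^m\epsilon$ on this line. Hadamard's three-lines theorem now yields
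\[
|\Theta(0)|\le(4/\kappa)^m\epsilon^{\kappa q/(4+\kappa q)}\le(4/\kappa)^m\epsilon^{\kappa q/5}.\qedhere
\]
\end{proof}

\subsection{Collapsing one direction at a time}

\begin{proof}[Proof of Theorem~\ref{thm:tv}]
Let $G$, $D$ and $\Lambda$ be as in Proposition~\ref{prop:probe}. For large $N$ we have $G^d\le D$. Let $(t_1^*,\dots,t_d^*)$ be the first difference. Starting with $X^{(d)}=X$, we choose probes $\Psi_d,\dots,\Psi_1$ and define
\[
X^{(r-1)}(t_1,\dots,t_{r-1})=\Psi_r\big[X^{(r)}(t_1,\dots,t_{r-1},\cdot\,)\big],
\]
and likewise for $Y$. All these arrays are bounded by $1$.

Suppose that $X^{(r)}$ and $Y^{(r)}$ agree lexicographically before $(t_1^*,\dots,t_r^*)$, and that they differ there by at least $\exp(-G^{d-r})$. This holds for $r=d$. Let $\Psi_r$ be the probe that Proposition~\ref{prop:probe} gives for the two fibers over $(t_1^*,\dots,t_{r-1}^*)$. The fibers over earlier positions coincide, so the same statement holds for $r-1$. We end with two numbers that satisfy
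\begin{equation}\label{eq:gap}
|X^{(0)}-Y^{(0)}|\ge e^{-G^d}.
\end{equation}

\medskip\noindent\emph{Expanding the probes.}
A probe is a rooted tree with one label at each node. The root has label $s_0$. A product $\prod_lK_{s_l}g_l$ at a node gives it children with labels $s_l$. The leaves read $u$ or $\bar u$.

Let $F_1$ be the tree of $\Psi_1$. Let the forest $F_{r+1}$ contain one copy of the tree of $\Psi_{r+1}$ for each leaf of $F_r$, conjugated if that leaf reads a conjugate. The forest $F_r$ has total cost at most $G^r$, so it has at most $G^r\le D$ nodes. Put $Q=dG^d$.

A \emph{placement} gives each node $\alpha$ of each forest a position $t_\alpha\in\NN$, at most the position of its parent. The \emph{interval} of $\alpha$ runs from $t_\alpha$ to the position of its parent, or from $0$ to $t_\alpha$ if $\alpha$ is a root. Denote its length by $|\alpha|$. Unfolding the definitions expresses $X^{(0)}$ as an absolutely convergent sum over placements. Each term is
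\[
\prod_\alpha c_{s_\alpha}e^{-s_\alpha|\alpha|}
\]
times one entry of $X$ for each leaf of $F_d$. The coordinates of that entry are the positions of the leaf and of the leaves of $F_{d-1},\dots,F_1$ from which it arose.

Group the placements by the order of the positions within each forest, including ties. There are at most $Q^Q$ classes. Within a class, the distinct positions $i_{r,1}<\dots<i_{r,m_r}$ used by $F_r$ range over all increasing tuples. Since $X$ is binary, the product of entries is $X_g$ for a fixed pattern, with $m\le Q$. The exponential factor equals
\[
\prod_{r,l}Z_{r,l}^{\,i_{r,l}-i_{r,l-1}},\qquad i_{r,0}=0,\qquad Z_{r,l}=\exp\Big(-\sum_\alpha s_\alpha\Big),
\]
where the sum is over the nodes of $F_r$ whose intervals span the $l$th gap. Some root lies at $i_{r,m_r}$, and its interval spans every gap, so $|Z_{r,l}|<1$. The class therefore contributes $\gamma\Phi_X(Z)$, where $|\gamma|\le1$ and neither $\gamma$ nor $Z$ depends on $X$. The same expansion holds for $Y$. By~\eqref{eq:gap}, some class satisfies
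\begin{equation}\label{eq:class}
|\Phi_X(Z)-\Phi_Y(Z)|\ge e^{-G^d}Q^{-Q}.
\end{equation}

\medskip\noindent\emph{Locating the point $Z$.}
Each coordinate of $Z$ has the form $z=e^{-\beta-i\theta}$, where $\beta+i\theta$ is a sum of at most $D$ admissible labels. By Cauchy--Schwarz, $|\theta|\le\Lambda\beta+\sqrt{\Lambda\beta}$. Hence $\min(\theta^2,4)\le4\Lambda\beta$. Since $1-|z|^2=2|z|\sinh\beta\ge2|z|\beta$, we get
\[
|1-z|^2=(1-|z|)^2+4|z|\sin^2(\theta/2)\le(1+2\Lambda)(1-|z|^2).
\]
So Lemma~\ref{lem:lines} applies with $\kappa=1/(3\Lambda)$.

To bound the product in that lemma, we charge each gap to a node. In $F_r$, charge the first gap to a root at $i_{r,m_r}$. For $l\ge2$, charge the $l$th gap to a node at $i_{r,l-1}$ whose parent, if it has one, lies at a larger position. The charged nodes have different positions, so they are distinct.

If the $l$th gap is charged to $\alpha$, then $|Z_{r,l}|\le e^{-\Re s_\alpha}$. When $\alpha$ is not a root, this holds because its interval spans the gap. When $\alpha$ is a root, it holds because the interval of some root spans the gap, and all roots of $F_r$ have labels with the same real part. Therefore
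\[
\prod_{r,l}|1-Z_{r,l}|^{-1}\le\prod_\alpha c_{s_\alpha}^{-1}\le e^Q .
\]

\medskip\noindent\emph{Returning to traces.}
By~\eqref{eq:gf}, the series $\Phi_X-\Phi_Y$ satisfies the hypothesis of Lemma~\ref{lem:lines} with $\epsilon=\TV(X,Y)$. Together with~\eqref{eq:class}, this gives
\[
e^{-G^d}Q^{-Q}\le(12\Lambda)^Qe^{2Q}\,\TV(X,Y)^{q/(15\Lambda)} .
\]
Thus
\[
\log\frac1{\TV(X,Y)}\le\frac{15\Lambda Q}{q}\big(3+\log(12\Lambda Q)\big)=q^{-1}(\log N)^{2d}e^{O_d(\sqrt{\log\log N})}.\qedhere
\]
\end{proof}

\section{Sparsity and Strings with Few Runs}\label{sec:runs}

In this section $q$ is a fixed positive constant, and $n$ is sufficiently large.

\begin{theorem*}[Restatement of Theorem~\ref{thm:runs}]
Any $x\in\{0,1\}^n$ with at most $k$ runs, where $k\ge3$, can be recovered with high probability from $n^{O(1)}\exp((\log k)^2e^{O(\sqrt{\log\log k})})$ traces.
\end{theorem*}

\begin{proof}
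By the union bound of Section~\ref{sec:tensors}, it suffices to bound $\TV(x,y)$ from below for two distinct candidates. Append $01$ to both strings. This cannot increase $\TV(x,y)$, since the new traces can be generated from the old ones. Let $t^*<n$ be the first difference, and put $N=\lceil(k\log n)^{20}\rceil$.

\medskip\noindent\emph{Choosing landmarks.}
Start with $t_1=0$. Given $t_l\le t^*$, let $h_l=t^*-t_l$, and stop if $h_l\le N$. Otherwise $k\le h_l^{0.05}$. The $\lfloor h_l^{0.9}\rfloor$ positions just before $t^*$ then contain a block $B_l$ of at least $h_l^{0.8}$ consecutive positions, on which both strings have a constant value $b_l$. The $l$th \emph{landmark} of each string is its first occurrence of $1-b_l$ after $B_l$. It exists because of the appended bits. There are two cases.
\begin{enumerate}
\item The landmark of $x$ precedes $t^*$. Then $y$ has the same landmark. Let $t_{l+1}$ be the position after it, and continue. We have $0\le h_{l+1}\le h_l^{0.9}$.
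\item The landmark of $x$ does not precede $t^*$. Then exactly one of the two strings has its landmark at $t^*$. We stop.
\end{enumerate}
This produces $m=O(\log\log n)$ landmarks. Let $x'$ and $y'$ be the suffixes after the last landmark, or the whole strings if $m=0$.

If the lengths of $x'$ and $y'$ differ, then the mean lengths of their traces differ by at least $q$, so $\TV(x',y')\ge q/(n+2)$. Otherwise their first difference is at a position at most $N$, and Theorem~\ref{thm:tv} applies. In both cases $\TV(x',y')\ge\tau$, where
\[
\log(1/\tau)=O\Big(\log n+(\log N)^2e^{O(\sqrt{\log\log N})}\Big).
\]
Fix a set $\mathcal E$ of strings with $\Pr[\tilde x'\in\mathcal E]-\Pr[\tilde y'\in\mathcal E]\ge\tau$.

\medskip\noindent\emph{An ideal scan.}
Let $j_l$ be the integer part of $q$ times the distance from $t_l$ to the middle of $B_l$. By Hoeffding's inequality, the $j_l$th retained bit at or after $t_l$ lies in $B_l$, except with probability at most $2\exp(-q^2N^{0.6}/8)$.

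For $g\in\NN^m$, consider the following scan of an input string together with its deletions. A cursor starts before the first bit. In round $l=1,\dots,m$ it makes two moves:
\begin{enumerate}
\item It moves just past the $j_l$th retained bit ahead of it.
\item It moves just past the $(g_l+1)$th occurrence of $1-b_l$ ahead of it, counting both retained and deleted occurrences.
\end{enumerate}
The scan accepts if all moves are possible and the retained bits ahead of the final cursor form a string in $\mathcal E$. Let $a_g$ be the acceptance probability for $x$ minus that for $y$.

For $g=0$, the scan visits exactly the landmarks unless one of the first moves misses its block. Since $N^{0.6}\ge(\log n)^{12}$, we obtain
\[
a_0\ge\tau-4m\exp(-q^2N^{0.6}/8)\ge\tau/2 .
\]

\medskip\noindent\emph{A scan of the trace.}
Now change the second move so that it counts only retained occurrences, and let $a'_g$ be the corresponding difference of probabilities. Acceptance now depends only on the trace, so $|a'_g|\le\TV(x,y)$.

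In both scans, given what has happened so far, the deletions ahead of the cursor keep their original law. Given the cursor, the $(j+1)$th occurrence of $1-b_l$ ahead of it, if there is one, is the $(j'+1)$th retained occurrence with probability $q\binom j{j'}q^{j'}p^{j-j'}$. This event is independent of the deletions beyond that occurrence. Applying this in each round gives the polynomial identity
\[
\sum_ga'_gW^g=q^m\sum_ga_g(p+qW)^g .
\]
Lemma~\ref{lem:lines}, with $Z=0$ and $\kappa=1$, yields $\tau/2\le a_0\le4^m\,\TV(x,y)^{q/5}$. Hence
\[
\log\frac1{\TV(x,y)}=O\Big(\log n+(\log N)^2e^{O(\sqrt{\log\log N})}\Big).
\]
If $k\le\log n$, the right side is $O(\log n)$. If $k>\log n$, then $\log N=O(\log k)$. Either way the theorem follows.
\end{proof}

\section{Conclusion}

For fixed $d$ and fixed $p\in(0,1)$, Theorem~\ref{thm:main} and the lower bound of~\cite{OAIlower} show that tensor reconstruction has quasipolynomial, but not polynomial, sample complexity. The natural sharp statement would be that $n^{\Theta(\log\log n)}$ traces are necessary and sufficient in every fixed dimension. We have neither proved nor refuted it.

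Our proof loses in two places. First, each squaring of the scale multiplies the exponent by $4+o(1)$, whereas reaching $\exp((\log n)^{1+o(1)})$ for strings by this route would require $2+o(1)$. Section~\ref{sec:sequences} never uses the fact that the input is binary, and doing so might help. Second, the directions of a tensor are treated in turn, so their losses multiply. We do not know whether the true exponent of $\log n$ depends on $d$.

\appendix

\section{Products of Coefficients: Technical Details}\label{app:window}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Put $\beta=1/\sigma$ and $c=1-e^{-\beta}$, so that $1/c\le2P$. All integrals below are over $[-\pi,\pi]$ in each variable, with respect to normalized Lebesgue measure.

\medskip\noindent\emph{The spectrum of the window.}
For real $\gamma$ with $|\gamma|\le5\beta$, let $\hat w_\gamma(\omega)=\sum_tw(t)e^{(\gamma-i\omega)t}$. We claim that
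\begin{equation}\label{eq:decay}
|\hat w_\gamma(\omega)|\le P^{O(1)}\ \text{ for all }\omega,\qquad
|\hat w_\gamma(\omega)|\le P^{O(1)}e^{-6E}\ \text{ for }\Omega\le|\omega|\le\pi .
\end{equation}
The first bound holds because $L\le P^2$ and $e^{\beta L}\le P^2$. For the second, factor $\hat w_\gamma$ according to the convolution that defines $w$. The indicator of $[-L,L]$ contributes at most $P^{O(1)}$. We have $|\gamma|\ell\le1$ and
\[
|1-e^{\gamma-i\omega}|\ge2e^{\gamma/2}|\sin(\omega/2)|\ge|\omega|/3 .
\]
So each of the $\lceil E\rceil$ uniform distributions contributes
\[
\frac{|1-e^{(\gamma-i\omega)\ell}|}{\ell\,|1-e^{\gamma-i\omega}|}\le\frac{12}{\ell\Omega}=\frac{72}M\le e^{-6}.
\]
This proves~\eqref{eq:decay}.

\medskip\noindent\emph{One coefficient.}
Put $s_l=\beta+i(\omega_l-\xi_l)$. By Fourier inversion,
\[
w(t')e^{-i\xi_lt'}=\int\hat w_{-\beta}(\omega_l)\,e^{s_lt'}\,d\omega_l .
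\]
Let $t\ge2L$, so that $w(t')=0$ for $t'>t$. Multiply by $g_l^u(t')$ and sum over $t'\le t$ to get
\begin{equation}\label{eq:one}
U_{g_l}(\xi_l)=\frac1{2Sc}\int\hat w_{-\beta}(\omega_l)\,e^{s_lt}\,(K_{s_l}g_l)^u(t)\,d\omega_l .
\end{equation}
The same identity holds with $V$ and $v$. Its left side does not depend on $t$, so we are free to average over $t$.

\medskip\noindent\emph{The product.}
Let $\phi(t)=w(t-3L)/S$, a probability distribution supported in $[2L,5L]$. Define
\[
\hat\phi(\omega_0)=\sum_t\phi(t)e^{((r+1)\beta-i\omega_0)t}=S^{-1}e^{3L((r+1)\beta-i\omega_0)}\,\hat w_{(r+1)\beta}(\omega_0).
\]
This function also satisfies the two bounds in~\eqref{eq:decay}. Fourier inversion gives, for every integer $t$,
\[
\phi(t)\prod_{l=1}^re^{s_lt}=\int\hat\phi(\omega_0)e^{-s_0t}\,d\omega_0,\qquad s_0=\beta-i\Big(\omega_0+\sum_{l=1}^r(\omega_l-\xi_l)\Big).
\]
Multiply the identities~\eqref{eq:one} for $l=1,\dots,r$, subtract the corresponding product for $v$, and average over $t$ with weight $\phi(t)$. Writing $f=\prod_lK_{s_l}g_l$, we obtain
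\[
\prod_lU_{g_l}(\xi_l)-\prod_lV_{g_l}(\xi_l)=(2Sc)^{-r}\int\hat\phi(\omega_0)\prod_{l=1}^r\hat w_{-\beta}(\omega_l)\;\Delta_f(s_0)\,d\omega_0\cdots d\omega_r .
\]
The sum over $t\ge0$ may be exchanged with the integral because $\Re s_0>0$.

Where $|\omega_0|,\dots,|\omega_r|\le\Omega$, we have $|\Im s_0|\le6\Omega=M^2/\sigma$ and $|\Im s_l+\xi_l|\le\Omega$ for $1\le l\le r$. There $|\Delta_f(s_0)|\le\epsilon$ by hypothesis. Elsewhere $|\Delta_f(s_0)|\le2/c$, and one of the other factors is at most $P^{O(1)}e^{-6E}$. All remaining factors are at most $P^{O(1)}$, which proves the lemma.
\end{proof}

\end{document}
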